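\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{restatefour}{Theorem \ref{fourspace}}
\newtheorem*{restategeneral}{Theorem \ref{general}}
\newtheorem*{restategraded}{Proposition \ref{graded}}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Rt}{\widetilde{R}}
\newcommand{\Omt}{\widetilde{\Omega}}
\newcommand{\Tht}{\widetilde{\Theta}}
\DeclareMathOperator{\Hom}{Hom}
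\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\coker}{coker}
\newcommand{\EExt}{\underline{\mathrm{Ext}}}
\newcommand{\RHHom}{R\underline{\mathrm{Hom}}}

\numberwithin{equation}{section}

\title{\textbf{Curve Singularities in Four-Space Are Not Rigid}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A long-standing conjecture asserts that every singular point of a reduced curve has a nontrivial first-order deformation. We prove it in embedding dimension four, the first dimension containing curves that cannot be smoothed. The proof deforms the curve as a module over the ambient space and yields an exact formula in every characteristic: $\dim T^1 - \frac{1}{2}\dim T^2$ equals Deligne's number $3\delta - m_1$. In arbitrary embedding dimension, we express the difference between $\dim T^1$ and Deligne's number through Illusie's obstruction to deforming modules, and obtain a lower bound for $\dim T^1$.
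\end{abstract}

\maketitle

\section{Introduction}

Let $A' \rightarrow A$ be a squarezero extension of rings with kernel $J$, and let $M$ and $M'$ be $A$-modules. The extensions of $M$ by $M'$ over $A'$ are governed by Illusie's exact sequence \cite[IV.3.1]{illusie}
\begin{equation}\label{illusieseq}
0 \rightarrow \Ext^1_A(M, M') \rightarrow \Ext^1_{A'}(M, M') \overset{\theta}{\rightarrow} \Hom_A(J \otimes M, M') \rightarrow \Ext^2_A(M, M').
\end{equation}
Here $\theta$ records the action of $J$ on an extension, and the last arrow is the obstruction. Herr \cite{herr} constructs this sequence without the cotangent complex and identifies the obstruction with the class of a gerbe, up to sign.

Such a classification names the group that counts deformations, but does not tell us whether that group is zero. This paper concerns one of the oldest cases in which the answer is unknown.

Fix an algebraically closed field $k$. A \textit{curve singularity} is the local ring $R$ of a reduced curve over $k$ at a singular closed point. Write $T^1$ for its space of first-order deformations, $T^2$ for its obstruction space, and $\tau = \dim T^1$. The singularity is \textit{rigid} if $\tau = 0$.

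\begin{question}\label{question}
Does every curve singularity have a nontrivial first-order deformation and, if so, how many does it have?
\end{question}

The conjectured answer to the first half is yes \cite[Conjecture II.1.11]{gls}, \cite{greuelsurvey}. For the second half, there is an expected number.

\begin{definition}\label{deligne}
Let $\Rt$ be the normalization of $R$ and $\cc \subseteq R$ the conductor. Put
\[\delta = \dim \Rt/R, \qquad \ell = \dim R/\cc, \qquad m_1 = [\Der_k(\Rt) : \Der_k(R)],\]
the brackets denoting the relative index of two lattices (Section \ref{normal}). The \textit{Deligne number} of $R$ is
\[e = 3\delta - m_1.\]
\end{definition}

Deligne proved that every smoothing component of the versal deformation space has dimension $e$ \cite[2.27]{sga7}. One always has $e \geq \delta > 0$ (Lemma \ref{epositive}), so a smoothable singularity is not rigid. This disposes of curves in three-space \cite{schaps}. In four-space there are unions of lines which cannot be smoothed \cite{greuel}, and Deligne's theorem says nothing about them.

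Our main theorem, proved in Section \ref{fourfold}, answers both halves of Question \ref{question} in four-space.

\begin{theorem}\label{fourspace}
Every curve singularity of embedding dimension at most four satisfies
\[\dim T^1 = e + \tfrac{1}{2} \dim T^2.\]
\end{theorem}

There is no hypothesis on the characteristic, the branches, the number of equations or the smoothability of the curve. Formal and complex analytic germs are covered as well (Remark \ref{formal}).

\begin{corollary}\label{maincor}
Let $R$ be a curve singularity of embedding dimension at most four.
\begin{enumerate}
\item $R$ is not rigid. More precisely, $\tau \geq e \geq \delta$.
\item The dimension of $T^2$ is even, and $T^2 = 0$ if and only if $\tau = e$.
\item If $R$ is smoothable, its versal deformation space is smooth if and only if $T^2 = 0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two statements follow from Theorem \ref{fourspace} and Lemma \ref{epositive}. If $T^2 = 0$, deformations are unobstructed. Conversely, if $R$ is smoothable and the versal space is smooth, then that space is a single smoothing component of dimension $\tau$. Deligne's theorem gives $\tau = e$, and so $T^2 = 0$.
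\end{proof}

Some bound on the embedding dimension is needed in Theorem \ref{fourspace}. Stevens found ten lines in six-space with $\tau = 15$, $e = 20$ and $T^2 = 0$ \cite[\S 1]{stevens}. In Section \ref{illusiesection} we use \eqref{illusieseq} to compute $\tau - e$ in every embedding dimension (Proposition \ref{exactformula}) and to limit how negative it can be.

\begin{theorem}\label{general}
Every curve singularity of embedding dimension $n \geq 3$ satisfies
\[\tau \geq e - (n-3)\ell \geq 2\delta - (n-2)\ell.\]
\end{theorem}

Thus $R$ is not rigid once $\delta/\ell > (n-2)/2$. This applies, for instance, to any sufficiently large union of smooth branches with general tangent directions (Corollary \ref{ordinary}). Section \ref{gradedsection} records a short complement.

\begin{proposition}\label{graded}
In characteristic zero, no quasi-homogeneous curve singularity is rigid.
\end{proposition}

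We do not settle Question \ref{question} in general. It remains open in every embedding dimension $n \geq 5$, where Theorem \ref{general} gives nothing for Gorenstein curves, since these have $\ell = \delta$. We also do not know whether $\tau \geq e$ when $n = 5$. All our results concern first-order deformations, and we make no claim that they are unobstructed.

Beyond the smoothable case, nonrigidity was known for almost complete intersections by Herzog \cite{herzog} and for monomial curves by Buchweitz \cite{monomial}; see the survey \cite{greuelsurvey}. The analogous conjecture for normal surfaces was recently proved by Chen, Hu, Wu and Yau \cite{chwy}, by unrelated methods. In contrast, Berger's conjecture on the torsion of $\Omega_R$ has been disproved by Gao \cite{gao}. Rigidity depends on the torsion of $\Omega_R \otimes \omega_R$ (Section \ref{gradedsection}), so the two problems agree for Gorenstein curves and differ in general.

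The idea behind Theorem \ref{fourspace} comes from Donaldson--Thomas theory. On a Calabi--Yau fourfold, Serre duality pairs $\Ext^1$ with $\Ext^3$ and $\Ext^2$ with itself, so that $\dim \Ext^1 - \frac{1}{2}\dim \Ext^2$ is controlled by Riemann--Roch \cite{caoleung, borisovjoyce, ohthomas}. We apply the same symmetry to the Ext sheaves of a singular curve in $\PP^4$. We have not found the resulting formula for singularities in the literature. Comparing $\tau$ with $e$ by linkage, as we do in Section \ref{illusiesection}, goes back to Buchweitz \cite{these}. The proof of Proposition \ref{graded} adapts Scheja's use of the Euler derivation \cite{scheja}, and that statement may well be known to experts.

Throughout, $\dim$ means dimension over $k$. The torsion submodule of a finitely generated $R$-module is its largest submodule of finite length. Underlined Hom and Ext denote sheaves.

\section{The Normal Module}\label{normal}

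In this section, we relate $T^1$ and $T^2$ to the self-extensions of $R$ as a module over an ambient ring. We then show how the Deligne number enters the Euler characteristic of the normal sheaf.

Write $K$ for the total ring of fractions of $R$. A \textit{lattice} in a finitely generated $K$-module is a finitely generated $R$-submodule spanning it. The \textit{relative index} of two lattices is
\[[\Lambda : \Lambda'] = \dim \Lambda/(\Lambda \cap \Lambda') - \dim \Lambda'/(\Lambda \cap \Lambda').\]
It satisfies $[\Lambda : \Lambda''] = [\Lambda : \Lambda'] + [\Lambda' : \Lambda'']$.

The modules $\Theta = \Der_k(R)$ and $\Tht = \Der_k(\Rt)$ are lattices in $\Der_k(K)$, and $m_1 = [\Tht : \Theta]$. In positive characteristic neither need contain the other. The module $\Omt = \Omega_{\Rt/k}$ and the dualizing module $\omega$ of $R$ are lattices in $\Omega_{K/k}$. We use two classical facts \cite[IV.9--11]{serre}:
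\begin{equation}\label{rosenlicht}
[\omega : \Omt] = \delta, \qquad\qquad \dim \Rt/\cc \leq 2\delta.
\end{equation}
The second says that $\ell \leq \delta$.

\begin{lemma}\label{epositive}
We have $e \geq 2\delta - \ell \geq \delta > 0$.
\end{lemma}

\begin{proof}
A derivation in $\cc\Tht$ maps $\Rt$ into $\cc$, so it preserves $R$. Since $\Tht$ is free of rank one over $\Rt$,
\[m_1 \leq [\Tht : \cc\Tht] = \dim \Rt/\cc = \delta + \ell.\]
This is the first inequality. The second is \eqref{rosenlicht}, and $\delta > 0$ because $R$ is singular.
\end{proof}

Present $R = P/I$, where $P$ is the local ring of a smooth variety of dimension $n$. The \textit{normal module} is $N = \Hom_P(I, R)$. Choose a surjection $F \rightarrow I$ from a finite free $P$-module. Let $U$ be its kernel, and let $U_0 \subseteq U$ be generated by the Koszul relations. By definition \cite{ls},
\[T^1 = \coker\big(\Der_k(P, R) \rightarrow N\big), \qquad T^2 = \coker\big(\Hom_P(F, R) \rightarrow \Hom_P(U/U_0, R)\big).\]
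These modules are independent of the choices and vanish at smooth points. In particular, they have finite length.

\begin{lemma}\label{extgroups}
The module $\Ext^1_P(R, R) = N$ is torsion-free of rank $n-1$ over $R$. The torsion submodule of $\Ext^2_P(R, R)$ is $T^2$.
\end{lemma}

\begin{proof}
The restriction $\Hom_P(P, R) \rightarrow \Hom_P(I, R)$ is zero, which gives $\Ext^1_P(R, R) = N$. This module is torsion-free because $R$ is. Its rank is $n-1$ because $R$ is generically smooth.

Next,
\[\Ext^2_P(R, R) = \Ext^1_P(I, R) = \coker\big(\Hom_P(F, R) \rightarrow \Hom_P(U, R)\big).\]
Every map $F \rightarrow R$ kills $U_0 \subseteq IF$. Restriction to $U_0$ therefore gives an exact sequence
\[0 \rightarrow T^2 \rightarrow \Ext^2_P(R, R) \rightarrow \Hom_P(U_0, R).\]
The left term has finite length and the right term is torsion-free.
\end{proof}

Now let $C$ be a reduced curve in a smooth projective variety $Y$ of dimension $n$. Write $\NN = \underline{\Hom}(\mathscr{I}_C, \OO_C)$ for its normal sheaf. A subscript $x$ refers to the local ring at a singular point $x \in C$.

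\begin{lemma}\label{normalchi}
We have
\[\chi(\NN) = -K_Y \cdot C + (n-3)\chi(\OO_C) + \sum_x (\tau_x - e_x).\]
\end{lemma}

\begin{proof}
Let $\Theta_C$ be the sheaf of derivations of $\OO_C$. There is an exact sequence
\[0 \rightarrow \Theta_C \rightarrow T_Y|_C \rightarrow \NN \rightarrow \bigoplus_x T^1_x \rightarrow 0.\]
Riemann--Roch gives $\chi(T_Y|_C) = -K_Y \cdot C + n\chi(\OO_C)$.

On the normalization $\widetilde{C}$, each component of genus $g$ contributes $3 - 3g$ to $\chi(\Theta_{\widetilde{C}})$. Hence
\[\chi(\Theta_{\widetilde{C}}) = 3\chi(\OO_{\widetilde{C}}) = 3\chi(\OO_C) + 3\sum_x \delta_x.\]
The sheaf $\Theta_C$ and the pushforward of $\Theta_{\widetilde{C}}$ are subsheaves of the sheaf of rational vector fields, and they agree away from the singular points. Comparing each with their intersection gives
\[\chi(\Theta_C) = \chi(\Theta_{\widetilde{C}}) - \sum_x m_{1,x} = 3\chi(\OO_C) + \sum_x e_x.\]
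Take Euler characteristics in the exact sequence to conclude.
\end{proof}

It remains to compute $\chi(\NN)$ in a second way.

\section{Duality on a Fourfold}\label{fourfold}

This section proves Theorem \ref{fourspace}. Let $Y = \PP^4$, and let $C \subseteq Y$ be a reduced curve of degree $d$. Consider the perfect complex of self-extensions of the module $\OO_C$, together with its cohomology sheaves:
\[\EE = \RHHom_Y(\OO_C, \OO_C), \qquad \EE^i = \EExt^i_Y(\OO_C, \OO_C).\]
A reduced curve is Cohen--Macaulay, so $\OO_C$ has projective dimension three and $\EE^i = 0$ unless $0 \leq i \leq 3$. We have $\EE^0 = \OO_C$, and $\EE^1 = \NN$ by Lemma \ref{extgroups}.

For a coherent sheaf $G$ on $Y$ with support of dimension at most one, define $\deg G$ by $\chi(G(m)) = m \deg G + \chi(G)$. Call $G$ \textit{pure} if it has no nonzero subsheaf of finite length. Put $G^D = \EExt^3_Y(G, \OO_Y)$.

\begin{lemma}\label{duals}
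Let $G$ be as above.
\begin{enumerate}
\item The sheaf $\EExt^p_Y(G, \OO_Y)$ vanishes for $p \neq 3, 4$, and has finite length for $p = 4$.
\item If $G$ is pure, then $\EExt^4_Y(G, \OO_Y) = 0$, the sheaf $G^D$ is pure, and
\[\chi(G^D) = 5 \deg G - \chi(G).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The support of $G$ has codimension at least three. The local rings of $Y$ are regular, of dimension four at closed points and smaller dimension elsewhere. This proves (1).

If $G$ is pure, its nonzero stalks at closed points are Cohen--Macaulay of dimension one. They have projective dimension three, and their duals are again Cohen--Macaulay of dimension one. Since $G^D$ is the only nonzero Ext sheaf, Serre duality gives
\[-\chi(G^D) = \sum_i (-1)^i \dim \Ext^i_Y(G, \OO_Y) = \chi(G(-5)) = \chi(G) - 5\deg G. \qedhere\]
\end{proof}

The next lemma is the symmetry on which the theorem rests. It expresses $\EE^2$ and $\EE^3$ in terms of $\EE^0$, $\EE^1$ and the obstruction spaces.

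\begin{lemma}\label{selfdual}
There are an isomorphism $\EE^3 \simeq \OO_C^D$ and an exact sequence
\[0 \rightarrow \bigoplus_x T^2_x \rightarrow \EE^2 \rightarrow \NN^D \rightarrow 0.\]
\end{lemma}

\begin{proof}
Write $(-)^\vee = \RHHom_Y(-, \OO_Y)$. Since $\OO_C$ is perfect on $Y$, we have $\EE \simeq \OO_C^\vee \otimes^L \OO_C$, and therefore $\EE^\vee \simeq \EE$. The spectral sequence for the dual of a complex becomes
\[E_2^{p,q} = \EExt^p_Y(\EE^{-q}, \OO_Y) \Rightarrow \EE^{p+q}.\]
Each $\EE^i$ is supported on $C$. By Lemma \ref{duals}, only the adjacent columns $p = 3, 4$ can be nonzero. All differentials vanish, and we obtain exact sequences
\begin{equation}\label{twocolumns}
0 \rightarrow \EExt^4_Y(\EE^{4-i}, \OO_Y) \rightarrow \EE^i \rightarrow (\EE^{3-i})^D \rightarrow 0.
\end{equation}

For $i = 3$, the left term is zero because $\EE^1 = \NN$ is pure. This gives the isomorphism.

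For $i = 2$, the left term has finite length and the right term $\NN^D$ is pure. The left term is thus the largest subsheaf of $\EE^2$ of finite length. Lemma \ref{extgroups} identifies it with $\bigoplus_x T^2_x$.
\end{proof}

\begin{lemma}\label{eulerzero}
We have $\sum_i (-1)^i \chi(\EE^i) = 0$.
\end{lemma}

\begin{proof}
The Grothendieck ring of $Y$ is $\mathbb{Z}[h]/(h^5)$, where $h^j$ is the class of a linear subspace of codimension $j$. Comparing Hilbert polynomials shows that a sheaf supported in dimension at most one has class in the ideal $(h^3)$. Both $[\OO_C]$ and $[\OO_C^\vee] = -[\OO_C^D]$ lie in this ideal. Their product $[\EE]$ lies in $(h^6) = 0$.
\end{proof}

\begin{proposition}\label{secondchi}
Every reduced curve $C \subseteq \PP^4$ of degree $d$ satisfies
\[\chi(\NN) = 5d + \chi(\OO_C) + \tfrac{1}{2} \sum_x \dim T^2_x.\]
\end{proposition}

\begin{proof}
Write $t = \sum_x \dim T^2_x$. The sheaf $\NN$ has rank three on each component of $C$, so $\deg \NN = 3d$. Lemmas \ref{duals} and \ref{selfdual} give
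\[\chi(\EE^2) = t + 15d - \chi(\NN), \qquad \chi(\EE^3) = 5d - \chi(\OO_C).\]
Substituting in Lemma \ref{eulerzero}, we find
\begin{align*}
0 &= \chi(\OO_C) - \chi(\NN) + \big(t + 15d - \chi(\NN)\big) - \big(5d - \chi(\OO_C)\big) \\
&= 2\chi(\OO_C) - 2\chi(\NN) + 10d + t. \qedhere
\end{align*}
\end{proof}

\begin{restatefour}
Every curve singularity of embedding dimension at most four satisfies
\[\dim T^1 = e + \tfrac{1}{2} \dim T^2.\]
\end{restatefour}

\begin{proof}
By Lemma \ref{model}, there is a reduced curve $C \subseteq \PP^4$ with a single singular point, whose local ring there is $R$. Lemma \ref{normalchi} reads
\[\chi(\NN) = 5d + \chi(\OO_C) + \tau - e.\]
Compare this with Proposition \ref{secondchi}.
\end{proof}

Feeding the theorem back into Lemma \ref{normalchi} gives a formula on any fourfold. It extends the usual Riemann--Roch estimate for local complete intersection curves.

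\begin{corollary}
Let $C$ be a reduced curve in a smooth projective fourfold $Y$. The tangent space to the Hilbert scheme of $Y$ at $C$ has dimension
\[h^0(\NN) = -K_Y \cdot C + \chi(\OO_C) + \tfrac{1}{2}\sum_x \dim T^2_x + h^1(\NN). \]
\end{corollary}

\begin{remark}
The four coordinate axes in four-space have $\delta = 3$ and $m_1 = 4$, so $e = 5$. They have $\tau = 8$ and $\dim T^2 = 6$ \cite{bc}, in agreement with the theorem.
\end{remark}

\begin{remark}
The parity of the ambient dimension is essential. On $\PP^5$, duality exchanges $\EE^1$ with $\EE^3$, and the two occurrences of $\chi(\NN)$ in the Euler characteristic cancel instead of adding up.
\end{remark}

\section{Illusie's Exact Sequence}\label{illusiesection}

This section proves Theorem \ref{general}. We place the curve on a complete intersection surface, and use \eqref{illusieseq} to measure which first-order motions of the surface the curve can follow.

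Write $R = P/I$ with $P$ of dimension $n \geq 3$, and let $x_1, \dots, x_n$ be a regular system of parameters. The image of $I$ in $I/I^2 \otimes K$ spans a free $\Rt$-module $V$ of rank $n-1$.

\begin{lemma}\label{choosef}
There is a regular sequence $f_1, \dots, f_{n-1} \in I$ whose classes form an $\Rt$-basis of $V$.
\end{lemma}

\begin{proof}
Choose the $f_j$ successively in the $k$-span of a finite set of generators of $I$. We ask that $f_j$ avoid the associated primes of $(f_1, \dots, f_{j-1})$, none of which contains $I$. We also ask that it be independent of $f_1, \dots, f_{j-1}$ in the fiber of $V$ at each of the finitely many maximal ideals of $\Rt$. These conditions exclude finitely many proper subspaces, and $k$ is infinite.
\end{proof}

Fix such a sequence. It generates $I$ at the generic points of $R$. Evaluation at the $f_j$ embeds $N$ in $R^{\oplus(n-1)}$, and
\begin{equation}\label{sandwich}
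\cc^{\oplus(n-1)} \subseteq N \subseteq R^{\oplus(n-1)}.
\end{equation}
Indeed, a $K$-linear functional with values in $\cc$ on the $f_j$ maps all of $V$ into $\cc$.

Let $\mathfrak{g} \subseteq R$ be the image of the linked ideal $(f_1, \dots, f_{n-1}) : I$. We first give a local counterpart of Lemma \ref{normalchi}.

\begin{lemma}\label{localindex}
We have $\tau - e = \dim R/\mathfrak{g} - \dim R^{\oplus(n-1)}/N$.
\end{lemma}

\begin{proof}
The Jacobian matrix $(\partial f_j/\partial x_i)$ defines a map $R^{\oplus n} \rightarrow R^{\oplus(n-1)}$ with kernel $\Theta$. Its image $N_0$ lies in $N$, and $\tau = \dim N/N_0$. Let $\Delta_i$ be the maximal minor omitting $x_i$, and put
\[\kappa = \dim \Rt \Big/ \sum_i \Rt\Delta_i, \qquad \rho = \dim \Omt \Big/ \sum_i \Rt\, dx_i.\]

The same matrix defines a map $\Rt^{\oplus n} \rightarrow \Rt^{\oplus(n-1)}$. Its cokernel has length $\kappa$, as $\Rt$ is a product of principal ideal domains. Its kernel $\Theta'$ is the $\Rt$-dual of $\sum_i \Rt\, dx_i$, so $[\Theta' : \Theta] = \rho + m_1$. Its image therefore contains $N_0$ with index $n\delta - \rho - m_1$. Hence
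\begin{equation}\label{jacobianindex}
[R^{\oplus(n-1)} : N_0] = \kappa + (n\delta - \rho - m_1) - (n-1)\delta = \kappa + \delta - \rho - m_1.
\end{equation}

Put $B = P/(f_1, \dots, f_{n-1})$. Adjunction provides a generator $\eta$ of the dualizing module of $B$ such that $dx_i = \pm\Delta_i \eta$ at the generic points of $R$. The dualizing module of $R$ is $\omega = \Hom_B(R, B\eta) = \mathfrak{g}\eta$. The equations $dx_i = \pm\Delta_i\eta$ give $[\Rt\eta : \Omt] = \kappa - \rho$. Using \eqref{rosenlicht},
\[\dim R/\mathfrak{g} = [R\eta : \Rt\eta] + [\Rt\eta : \Omt] + [\Omt : \omega] = \kappa - \rho - 2\delta.\]
Together with \eqref{jacobianindex}, this says $[R^{\oplus(n-1)} : N_0] = \dim R/\mathfrak{g} + e$. Subtract $[R^{\oplus(n-1)} : N]$ from both sides.
\end{proof}

Now drop the last equation. Put
\[\mathfrak{f} = (f_1, \dots, f_{n-2}), \qquad A = P/\mathfrak{f}, \qquad A' = P/\mathfrak{f}^2, \qquad L = I/\mathfrak{f} \subseteq A.\]
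The ring $A$ is Gorenstein of dimension two. The module $L$ is maximal Cohen--Macaulay because $A/L = R$ has depth one. In particular, $\Ext^i_A(L, A) = 0$ for $i > 0$.

On the punctured spectrum of $A$, the module $L$ is invertible: it is the unit ideal away from the curve, and it is generated by the nonzerodivisor $f_{n-1}$ at the generic points of the curve. The map $A \rightarrow \End_A(L)$ is therefore an isomorphism on the punctured spectrum. Both sides have depth two, so it is an isomorphism.

The kernel $J = \mathfrak{f}/\mathfrak{f}^2$ of $A' \rightarrow A$ is free of rank $n-2$ over $A$. Since $\mathfrak{f}^2 \subseteq I^2$, we have $\Ext^1_{A'}(R, R) = \Hom_P(I/\mathfrak{f}^2, R) = N$. With $M = M' = R$, Illusie's sequence \eqref{illusieseq} becomes
\begin{equation}\label{illusiecurve}
0 \rightarrow \Hom_A(L, R) \rightarrow N \overset{\theta}{\rightarrow} R^{\oplus(n-2)} \rightarrow \Ext^2_A(R, R).
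\end{equation}
Up to sign, $\theta$ is evaluation at $f_1, \dots, f_{n-2}$.

\begin{definition}
The \textit{module of obstructions} $Z \subseteq \Ext^2_A(R, R)$ is the image of the last arrow of \eqref{illusiecurve}.
\end{definition}

\begin{proposition}\label{exactformula}
We have $\tau - e = \dim \Ext^1_A(L, L) - \dim Z$.
\end{proposition}

\begin{proof}
Evaluation at $f_{n-1}$ identifies $\Hom_A(L, R)$ with an ideal $\mathfrak{a} \subseteq R$, the intersection of $N$ with the last summand of $R^{\oplus(n-1)}$. By \eqref{illusiecurve},
\[\dim R^{\oplus(n-1)}/N = \dim Z + \dim R/\mathfrak{a}.\]

Apply $\Hom_A(L, -)$ to $0 \rightarrow L \rightarrow A \rightarrow R \rightarrow 0$ to get the exact sequence
\[\Hom_A(L, A) \rightarrow \Hom_A(L, R) \rightarrow \Ext^1_A(L, L) \rightarrow 0.\]
Evaluation at $f_{n-1}$ identifies $\Hom_A(L, A)$ with the ideal $f_{n-1}A : L$ of $A$, whose image in $R$ is $\mathfrak{g}$. Thus $\mathfrak{a}/\mathfrak{g} \simeq \Ext^1_A(L, L)$, and Lemma \ref{localindex} finishes the proof.
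\end{proof}

The module $Z$ has $n-2$ generators. We have two bounds for the submodule that each of them spans.

\begin{lemma}\label{cyclicbound}
For every $z \in Z$,
\[\dim Az \leq \ell \qquad \text{and} \qquad \dim Az \leq \dim \Ext^1_A(L, L).\]
\end{lemma}

\begin{proof}
By \eqref{sandwich}, the image of $\theta$ contains $\cc^{\oplus(n-2)}$. So $Z$ is a module over $R/\cc$, which gives the first bound.

Write $L^* = \Hom_A(L, A)$, and let $\mathfrak{t} \subseteq A = \End_A(L)$ be the image of $L \otimes L^*$. Its elements are the endomorphisms of $L$ that factor through a free module, so $\mathfrak{t}$ annihilates $\Ext^2_A(L, L)$. The vanishing of $\Ext^i_A(L, A)$ for $i > 0$ yields $A$-linear isomorphisms
\[\Ext^2_A(R, R) \simeq \Ext^1_A(L, R) \simeq \Ext^2_A(L, L).\]
Hence $\dim Az \leq \dim A/\mathfrak{t}$.

The map $L \otimes L^* \rightarrow A$ is an isomorphism on the punctured spectrum, and $A$ has depth two. Therefore
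\[H^1_\mm(L \otimes L^*) \simeq H^1_\mm(\mathfrak{t}) \simeq A/\mathfrak{t}.\]
By Lemma \ref{localduality}, the left side has the same length as $\Ext^1_A(L, L)$.
\end{proof}

\begin{restategeneral}
Every curve singularity of embedding dimension $n \geq 3$ satisfies
\[\tau \geq e - (n-3)\ell \geq 2\delta - (n-2)\ell.\]
\end{restategeneral}

\begin{proof}
Apply the second bound of Lemma \ref{cyclicbound} to one generator of $Z$ and the first bound to the other $n-3$. This gives
\[\dim Z \leq \dim \Ext^1_A(L, L) + (n-3)\ell.\]
The theorem follows from Proposition \ref{exactformula} and Lemma \ref{epositive}.
\end{proof}

A finite subset of $\PP^{n-1}$ is \textit{in general position} if, in each degree, it imposes the largest possible number of conditions on forms.

\begin{corollary}\label{ordinary}
Let $n \geq 3$, and suppose $R$ consists of $r > \binom{2n-3}{n-2}$ smooth branches in $n$-space, whose tangent directions are $r$ distinct points in general position in $\PP^{n-1}$. Then $R$ is not rigid.
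\end{corollary}

\begin{proof}
Define $d$ by $\binom{n+d-2}{d-1} < r \leq \binom{n+d-1}{d}$, so that $d \geq n-1$. Let $\mathfrak{r}$ be the Jacobson radical of $\Rt$. Forms of degree $j$ inject into $\mathfrak{r}^j/\mathfrak{r}^{j+1} \simeq k^r$ for $j < d$, and surject onto it for $j \geq d$. It follows that $\mathfrak{r}^d \subseteq R$, and that $R/\mathfrak{r}^d$ has dimension $s = \binom{n+d-1}{n}$. So $\ell \leq s$ and $\delta = dr - s$.

Since $r > \binom{n+d-2}{d-1} = ns/(n+d-1)$, Theorem \ref{general} gives
\[\tau \geq 2dr - ns > ns\left(\frac{2d}{n+d-1} - 1\right) \geq 0. \qedhere\]
\end{proof}

\section{Graded Curves}\label{gradedsection}

This section proves Proposition \ref{graded}. Write $\Omega = \Omega_{R/k}$. The kernel of $I/I^2 \rightarrow \Omega_{P/k} \otimes R$ is torsion, so $T^1 = \Ext^1_R(\Omega, R)$. Lemma \ref{localduality} then gives the well-known formula
\begin{equation}\label{torsionformula}
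\tau = \dim H^0_\mm(\Omega \otimes \omega).
\end{equation}

We call $R$ \textit{quasi-homogeneous} if its completion is that of a positively graded $k$-algebra at the irrelevant ideal. Since $\tau$ depends only on the completion, we may assume that $R$ is the localization of this graded algebra.

\begin{restategraded}
In characteristic zero, no quasi-homogeneous curve singularity is rigid.
\end{restategraded}

\begin{proof}
Choose minimal homogeneous generators $x_1, \dots, x_n$ of the maximal ideal $\mm$, with weights $w_i > 0$. The Euler derivation defines a surjection $\varepsilon : \Omega \rightarrow \mm$, with $\varepsilon(dx_i) = w_i x_i$. Both modules have rank one, so $\ker \varepsilon$ has finite length and is the torsion submodule of $\Omega$.

Suppose $R$ is not Gorenstein. The surjection $\Omega \otimes \omega \rightarrow \mm \otimes \omega$ has a kernel of finite length, so it is surjective on torsion submodules. The torsion of $\mm \otimes \omega$ is the kernel of $\mm \otimes \omega \rightarrow \omega$, which is $\Tor_1^R(k, \omega)$. As $\omega$ is not free, \eqref{torsionformula} gives
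\[\tau \geq \dim \Tor_1^R(k, \omega) > 0.\]

Suppose $R$ is Gorenstein. Then $\tau = \dim \ker \varepsilon$. For $i < j$, the form $w_i x_i\, dx_j - w_j x_j\, dx_i$ lies in $\ker \varepsilon$. The $k$-linear map
\[\Omega \overset{d}{\rightarrow} \Omega^2_{R/k} \rightarrow \Omega^2_{R/k} \otimes k = \textstyle\bigwedge^2 (\mm/\mm^2)\]
sends it to $(w_i + w_j)\, x_i \wedge x_j$. These images are linearly independent, so $\tau \geq \binom{n}{2} > 0$.
\end{proof}

\appendix

\section{Projective Models}

The proof of Theorem \ref{fourspace} passes from a singularity to a projective curve. We supply that step here.

\begin{lemma}\label{model}
Let $R$ be a curve singularity of embedding dimension at most four. There is a reduced curve $C \subseteq \PP^4$ with exactly one singular point $x$, such that $\OO_{C,x} \simeq R$.
\end{lemma}

\begin{proof}
Start with a reduced affine curve having local ring $R$ at $x$, and shrink it until $x$ is its only singular point. Adjoin the missing points at infinity of its normalization as smooth points. The result is a proper curve $C$, which admits an embedding in some $\PP^M$ with $M > 4$.

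Consider the union of the following subsets of $\PP^M$:
\begin{itemize}
\item the lines joining two distinct points of $C$, which sweep out dimension at most three;
\item the tangent lines at the smooth points, which sweep out dimension at most two;
\item the embedded Zariski tangent space at $x$, which has dimension at most four.
\end{itemize}
A general linear subspace of codimension five misses the closure of this union. Projection from it is a proper morphism $C \rightarrow \PP^4$, injective on points and on tangent spaces. It is therefore a closed immersion.
\end{proof}

\begin{remark}\label{formal}
The numbers $\tau$, $\dim T^2$, $\delta$, $\ell$ and $m_1$ depend only on the completion of $R$. Moreover, every reduced complete local $k$-algebra $S$ of dimension one with residue field $k$ is the completion of a local ring of a reduced curve. To see this, write the normalization of $S$ as $\prod_i k[[t_i]]$, and choose $c \geq 1$ with $\prod_i t_i^c k[[t_i]] \subseteq S$. The polynomials in $\prod_i k[t_i]$ that lie in $S$ form the coordinate ring of the required curve. Our results thus hold for formal germs, and for complex analytic germs.
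\end{remark}

\section{Local Duality}

We used the following form of Auslander's duality \cite{auslander} twice: for $M = M' = L$ in Section \ref{illusiesection}, and for $M = \Omega$ and $M' = R$ in Section \ref{gradedsection}.

\begin{lemma}\label{localduality}
Let $(S, \mm)$ be a Cohen--Macaulay local ring of dimension $d \geq 1$ with dualizing module $\omega_S$. Let $M$ be a finitely generated module which is locally free on the punctured spectrum, and let $M'$ be a maximal Cohen--Macaulay module. Then the Matlis dual of $\Ext^1_S(M, M')$ is
\[H^{d-1}_\mm\big(M \otimes \Hom_S(M', \omega_S)\big).\]
\end{lemma}

\begin{proof}
Put $M'' = \Hom_S(M', \omega_S)$. Since $M'$ is maximal Cohen--Macaulay, $M' \simeq R\Hom_S(M'', \omega_S)$. Hence
\[R\Hom_S(M, M') \simeq R\Hom_S(M \otimes^L M'', \omega_S).\]
Grothendieck's local duality identifies the Matlis dual of $\Ext^1_S(M, M')$ with $H^{d-1}_\mm(M \otimes^L M'')$.

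The modules $\Tor_i^S(M, M'')$ have finite length for $i > 0$. They therefore contribute to the local cohomology of this complex only in negative degrees. As $d - 1 \geq 0$, we may replace the derived tensor product by the ordinary one.
\end{proof}

\end{document}
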